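\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{claim}[definition]{Claim}
\newtheorem{problem}[definition]{Problem}

\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\CC}{\bar{\mathcal{C}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[The embedding problem for RAAGs]{The embedding problem for RAAGs in mapping class groups}
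\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each surface $S_{g,p}$ of sufficiently large complexity, no algorithm decides whether a given right-angled Artin group embeds in $\Mod(S_{g,p})$. The same holds for braid groups with sufficiently many strands, and for embeddings between two given right-angled Artin groups. This answers two questions of Kim and Koberda. In the positive direction, we extend the numerical embedding criterion of Katayama and Kuno from path graphs to all linear forests.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{right-angled Artin group} $G(\Gamma)$ of a simple graph $\Gamma$ is
\[
G(\Gamma)=\gen{V(\Gamma)\mid [u,v]=1 \text{ whenever $u$ and $v$ are not adjacent}}.
\]
For groups, $G\le H$ means that $G$ embeds in $H$. For graphs, $\Lambda\le\Gamma$ means that $\Lambda$ embeds in $\Gamma$ as an induced subgraph. Throughout, $S=S_{g,p}$ is a connected orientable surface of genus $g$ with $p$ punctures and $\chi(S)<0$. Its mapping class group is $\Mod(S)$ and its complexity is $\xi(S)=3g-3+p$. A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves, and two curves \emph{intersect} if their geometric intersection number is positive. The curve graph $\mathcal C(S)$ joins distinct curves that do not intersect, and its complement $\CC(S)$ joins curves that intersect. Koberda \cite[Theorem 1.1]{Kob} proved that $\Lambda\le\CC(S)$ implies $G(\Lambda)\le\Mod(S)$ for every finite graph $\Lambda$. The converse fails in general \cite{KK16}. Kim and Koberda posed the following two questions, in \cite[Question 1.1]{KK14} and \cite{KK13} respectively.

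\begin{problem}\label{problem}
\begin{enumerate}
\item Is there an algorithm which, given a finite graph $\Lambda$ and a surface $S$, decides whether $G(\Lambda)\le\Mod(S)$?
\item Is there an algorithm which, given finite graphs $\Lambda$ and $\Gamma$, decides whether $G(\Lambda)\le G(\Gamma)$?
\end{enumerate}
\end{problem}

Katayama and Kuno \cite[Theorem 1.3]{KaKu} settled (1) for the path graph $P_m$ on $m$ vertices. They showed that $G(P_m)\le\Mod(S_{g,p})$ exactly when $m\le\ell(g,p)$, where
\begin{equation}\label{ell}
\ell(g,p)=\begin{cases}
0&\text{if }(g,p)=(0,3),\\
2&\text{if }(g,p)=(0,4)\text{ or }(1,1),\\
p-1&\text{if }g=0,\ p\ge5,\\
p+2&\text{if }g=1,\ p\ge2,\\
2g+p+1&\text{if }g\ge2.
\end{cases}
\end{equation}
They later treated cycles, with or without an additional isolated vertex \cite{KaKu2}. Numerical criteria are also known for free abelian groups \cite{BLM} and for direct powers of the free group of rank two \cite{Ka1}. Aougab, Biringer and Gaster \cite{ABG} gave an algorithm deciding whether $\Lambda\le\CC(S)$. This settles (1) whenever the converse of Koberda's theorem holds, for instance when $\xi(S)\le2$ \cite{KK16}. For (2), algorithms were given by Casals-Ruiz \cite{CR} in dimension two and by Abgrall, Gurieva and Horbez \cite{AGH} in the square-free case. On the negative side, several decision problems about general subgroups of these groups are unsolvable \cite{Bri,Kaz}, and Kunc \cite{Kunc} proved that the analogue of (2) for partially commutative monoids is undecidable. To our knowledge both parts of Problem \ref{problem} have remained open.

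Our main theorem answers (1) in the negative, even when the surface is fixed.

\begin{theorem}\label{main}
There is a constant $\xi_0$ with the following property. If $\xi(S)\ge\xi_0$, then the set of finite graphs $\Lambda$ with $G(\Lambda)\le\Mod(S)$ is not recursively enumerable. In particular, no algorithm decides whether a given right-angled Artin group embeds in $\Mod(S)$.
\end{theorem}

Thus no computable criterion extends \eqref{ell} to all graphs. It does extend to all \emph{linear forests}, that is, finite disjoint unions of path graphs. For $m\ge2$ put
\[
c(m)=\begin{cases}m&\text{if }m\le3,\\ m-1&\text{if }m\ge4,\end{cases}
\qquad
\eta(m)=\begin{cases}1&\text{if }m\le5,\\ 2&\text{if }m\ge6.\end{cases}
\]

\begin{theorem}\label{forest}
Let $\Lambda$ be the disjoint union of $j\ge0$ isolated vertices and $k\ge0$ paths $P_{m_1},\dots,P_{m_k}$ with $m_i\ge2$. Put $C=\sum c(m_i)$ and $H=\sum\eta(m_i)$. Then $G(\Lambda)\le\Mod(S_{g,p})$ if and only if either
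\begin{equation}\label{ineq}
C-k+j\le 3g-3+p\quad\text{and}\quad C-\min\{g,H\}\le 2g-2+p,
\end{equation}
or $\Lambda=P_5$ and $(g,p)=(2,0)$.
\end{theorem}

For connected $\Lambda$ this is the theorem of Katayama and Kuno, on whose work our proof rests. It also contains the criteria of \cite{BLM} and \cite{Ka1} mentioned above.

The proof of Theorem \ref{main} has two further consequences. The first concerns the braid group $B_p$ and the pure braid group $PB_p$, and shows that \cite[Problem 1.1]{KaKu} has no algorithmic solution. The second answers Problem \ref{problem} (2).

\begin{corollary}\label{braid}
Fix $p\ge\xi_0+2$. No algorithm decides whether a given right-angled Artin group embeds in $B_p$, and none decides whether it embeds in $PB_p$.
\end{corollary}

\begin{corollary}\label{raag}
No algorithm decides, given finite graphs $\Lambda$ and $\Gamma$, whether $G(\Lambda)\le G(\Gamma)$. This remains true if $G(\Gamma)$ is required not to contain $\ZZ^{\xi_0+1}$.
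\end{corollary}

\begin{remark}
A value of $\xi_0$ can be read off from any polynomial defining a non-recursive Diophantine set. We do not estimate it, and we leave open the surfaces with $3\le\xi(S)<\xi_0$.
\end{remark}

To prove Theorem \ref{main}, we encode a Diophantine equation in a homomorphism from a group $F*\ZZ^2$, with $F$ free, which sends generators to multitwists. The homomorphism is injective exactly when the equation has no solution. We then add generators which force every embedding by multitwists to restrict to this homomorphism, up to conjugation and powers.

Section \ref{curves} constructs the curve systems that we need. Section \ref{multitwist} contains a rigidity lemma and an injectivity criterion, and Section \ref{tests} contains the encoding. Theorems \ref{main} and \ref{forest} are proved in Section \ref{proofs}, and the corollaries in Section \ref{applications}.

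\section{Curve systems on surfaces}\label{curves}

We begin with linear forests. By \cite[Theorem 2.2]{KaKu}, the number $\ell(g,p)$ is also the largest $m$ with $P_m\le\CC(S_{g,p})$. In this statement punctures may be replaced by boundary components. We call an induced path in $\CC(S)$ a \emph{chain}.

\begin{theorem}\label{forestcurves}
In the notation of Theorem \ref{forest}, $\Lambda\le\CC(S_{g,p})$ if and only if either \eqref{ineq} holds, or $\Lambda=P_5$ and $(g,p)=(2,0)$.
\end{theorem}

\begin{proof}
Since $\ell(2,0)=5$, we may exclude the case where $\Lambda=P_5$ and $(g,p)=(2,0)$. The case $k=0$ is clear, so let $k\ge1$.

Suppose that $\Lambda\le\CC(S)$. The $k$ chains fill pairwise disjoint connected essential subsurfaces $Y_1,\dots,Y_k$, and the $j$ remaining curves can be isotoped off them. Let $Y_i$ have genus $g_i$ and a total of $b_i$ punctures and boundary components. Put $e_i=2g_i-2+b_i$. We have $m_i\le\ell(g_i,b_i)$, and we claim that
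\begin{equation}\label{cost}
c(m_i)\le e_i+\min\{g_i,\eta(m_i)\}.
\end{equation}

Case $g_i\le1$. By \eqref{ell}, either $m_i=2=e_i+g_i$, or $e_i+g_i\ge3$ and $m_i\le e_i+g_i+1$. Both alternatives give \eqref{cost}.

Case $g_i\ge2$. Here $e_i\ge2$ and $m_i\le e_i+3$. This gives \eqref{cost} unless $m_i=5$ and $e_i=2$. But then $Y_i=S=S_{2,0}$, so $\Lambda=P_5$, which was excluded.

Since $\sum e_i\le 2g-2+p$ and $\sum g_i\le g$, summing \eqref{cost} gives the second inequality of \eqref{ineq}. Also $\xi(Y_i)=e_i+g_i-1\ge c(m_i)-1$. Pants decompositions of the $Y_i$, together with the $j$ remaining curves, form a multicurve on $S$. This gives the first inequality.

Conversely, assume \eqref{ineq}. Choose integers $0\le g_i\le\eta(m_i)$ with sum $g'=\min\{g,H\}$. Let $Y_i$ be the compact surface of genus $g_i$ with $c(m_i)+2-3g_i\ge1$ boundary components. By \eqref{ell} it contains a chain of length $m_i$. Moreover $-\chi(Y_i)=c(m_i)-g_i>0$ and $\xi(Y_i)=c(m_i)-1$. By the second inequality we can add pairs of pants to the $Y_i$ until the total Euler characteristic is $\chi(S)$. If there are now $N$ pieces, they have $2(N-1)+2(g-g')+p$ boundary components in all. Each piece has at least one, so the pieces can be glued into a connected surface along $N-1$ circles: attach them one at a time, in decreasing order of the number of boundary components. Glue $g-g'$ further pairs of boundary components and turn the last $p$ into punctures. The result is $S_{g,p}$. The gluing circles and pants decompositions of the $Y_i$ together form a pants decomposition of it. So there are $\xi(S)-(C-k)\ge j$ gluing circles. Any $j$ of them, together with the $k$ chains, span a copy of $\Lambda$.
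\end{proof}

For the rest of this section we assume $\xi(S)\ge4$. We write $d$ for the distance in $\mathcal C(S)$. Let $Y$ be a proper connected essential subsurface with $\xi(Y)\ge2$. A curve \emph{cuts} $Y$ if it cannot be isotoped off $Y$. For curves $x,y$ cutting $Y$, let $d_Y(x,y)$ be the diameter of the union of their projections to $\mathcal C(Y)$. We use two results of Masur and Minsky, from \cite[Theorem 3.1]{MM2} and \cite{MM1}.
\begin{enumerate}
\item[(M1)] There is a constant $M$ such that, if $d_Y(x,y)>M$, then every geodesic from $x$ to $y$ in $\mathcal C(S)$ has a vertex that does not cut $Y$. In particular, $x$ and $y$ then intersect.
\item[(M2)] If $f$ is supported on $Y$ and is pseudo-Anosov there, then $d_Y(f^i(x),y)\to\infty$ as $i\to\infty$.
\end{enumerate}

\begin{definition}
A curve is \emph{thin} if it is non-separating or bounds a twice-punctured disk. A non-empty multicurve $K$ is \emph{thin} if the surface cut along $K$ consists of some twice-punctured disks (possibly none) and one other component $S_K$, where $\xi(S_K)\ge2$ and some curve of $S_K$ is thin in $S$. Two curves \emph{determine} a multicurve $K$ if the curves intersecting neither of them are exactly the members of $K$.
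\end{definition}

If $K$ is thin, then every curve not in $K$ cuts $S_K$. Since $\xi(S)\ge4$, a single thin curve is a thin multicurve. Thin curves are the essentially non-separating curves of Wright \cite{Wr}, and the use of (M1) to move away from a given curve is taken from there.

\begin{lemma}\label{far}
Let $K$ be a thin multicurve, and let $\Omega$ be a finite set of curves, none of which is in $K$. Then there are thin curves $r,r'\notin K$ which determine $K$ and intersect every member of $\Omega$. If $K=\{x\}$, they can be chosen so that $d(\omega,r)=d(\omega,r')=d(\omega,x)+1$ for all $\omega\in\Omega$.
\end{lemma}

\begin{proof}
Put $Y=S_K$. Applying (M2) twice to a thin curve in $Y$, we find thin curves $r,r'$ in $Y$ such that $d_Y(r,r')$, $d_Y(r,\omega)$ and $d_Y(r',\omega)$ exceed $2M$ for all $\omega\in\Omega$. By (M1), both intersect every $\omega$. If a curve $y\notin K$ intersected neither, we would get $d_Y(r,r')\le d_Y(r,y)+d_Y(y,r')\le2M$. So $r$ and $r'$ determine $K$. If $K=\{x\}$, then by (M1) every geodesic from $\omega$ to $r$ or to $r'$ passes through $x$.
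\end{proof}

A finite graph $\Gamma$ is a \emph{blow-up} of a graph $\Theta$ if there is a map $\tau\colon V(\Gamma)\to V(\Theta)$ such that distinct vertices of $\Gamma$ are adjacent exactly when their images are equal or adjacent. The map need not be onto. The next lemma uses the realization of planar graphs by disks, as in Crisp--Wiest \cite{CW}.

\begin{lemma}\label{planar}
Let $\Theta$ be a finite planar graph, let $N=4|V(\Theta)|+|E(\Theta)|+4$, and suppose that $\xi(S)\ge4N$. Then every blow-up of $\Theta$ embeds in $\CC(S)$ as an induced subgraph, in such a way that every vertex is a thin curve and every non-empty set of pairwise non-adjacent vertices is a thin multicurve.
\end{lemma}

\begin{proof}
Draw $\Theta$ in the interior of a disk $D$. Thicken each vertex $\theta$, together with slightly more than half of each edge at $\theta$, to a disk $D_\theta$. Disks of adjacent vertices overlap in one lens, and other pairs are disjoint. Choose one more disk $D_*$, disjoint from the others. Make one hole in each lens, four holes in each $D_\theta$ away from the lenses, and four holes in $D_*$. There are $N$ holes, and from now on $D$, $D_\theta$ and $D_*$ denote the holed disks.

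If $p\ge N+2$, embed $D$ in $S$ so that its holes are punctures. Otherwise $g>N$, and we embed $D$ as an essential subsurface with $N+1$ boundary components and connected complement. If $\theta$ and $\theta'$ are adjacent, the outer boundaries of $D_\theta$ and $D_{\theta'}$ form no bigon, so they intersect.

We choose the curves of the blow-up one at a time. For a vertex over $\theta$, start with a curve in $D_\theta$ surrounding two holes. By (M2) and (M1) we can move it within $D_\theta$ so that it intersects
\begin{itemize}
\item the outer boundary of $D_{\theta'}$ for each neighbour $\theta'$ of $\theta$, and
\item every curve already chosen over $\theta$ or over a neighbour of $\theta$.
\end{itemize}
Indeed, each of these is a curve of $D_\theta$ or intersects its outer boundary, and therefore cuts $D_\theta$. Curves of pairwise non-adjacent vertices bound disjoint two-holed disks in $D$. Cutting $S$ along them gives one component containing $D_*$ and, in the punctured case only, some twice-punctured disks. Hence these curves are distinct and thin, and they form a thin multicurve.
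\end{proof}

We next use two theorems on the curve graph. Let $\Mod^\pm(S)$ be the extended mapping class group. A set of curves is \emph{rigid} if every injective map from it to $\mathcal C(S)$ which preserves disjointness is induced by an element of $\Mod^\pm(S)$.

\begin{theorem}[Aramayona--Leininger {\cite[Theorem 1.1]{AL}}]\label{AL}
If $\xi(S)\ge4$, every finite set of curves is contained in a finite rigid set whose pointwise stabilizer in $\Mod^\pm(S)$ is trivial.
\end{theorem}

\begin{theorem}[Wright {\cite[Theorem 1.1]{Wr}}]\label{Wright}
If $\xi(S)\ge4$, then for every curve $\omega$ and every integer $L\ge0$, the curves at distance $L$ from $\omega$ span a connected subgraph of $\mathcal C(S)$.
\end{theorem}

By following geodesics towards $\omega$, we see that the curves at distance at least $L$ from $\omega$ also span a connected subgraph.

The group $\Mod(S)$ has finitely many orbits of vertices and of oriented edges in $\mathcal C(S)$, and its vertex stabilizers are finitely generated (see \cite{FM}). We can therefore fix the following finite sets, which depend only on $S$.
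\begin{itemize}
\item A set $\cO$ containing exactly one curve from each orbit.
\item A symmetric set $\cG\subset\Mod(S)$ containing $1$ and generators for the stabilizer of each $o\in\cO$, such that every oriented edge is a translate of some $(o,t(o'))$ with $o,o'\in\cO$ and $t\in\cG$.
\item A set of curves $\cX_0\supset\cO$ with trivial pointwise stabilizer in $\Mod^\pm(S)$, and a rigid set $\cX\supset\bigcup_{t\in\cG}t\cX_0$.
\item A set of curves $\cX^+\supset\cX$ with the following property. Each $x\in\cX$ lies in a pants decomposition $\Pi\subset\cX^+$ such that, for each $y\in\Pi$, some $y^*\in\cX^+$ intersects $y$ and no other member of $\Pi$.
\end{itemize}
We call $U\subset\Mod(S)$ \emph{connected} if any two of its elements are joined within $U$ by steps $u\mapsto ut$ with $t\in\cG$.

\begin{definition}\label{anchor}
A finite set $R$ of curves \emph{anchors} a subset $R_0$ if there are a finite connected set $U\subset\Mod(S)$ with $U\cX^+\subset R$, and a finite sequence in $R$ containing all members of $R_0$, such that each term of the sequence lies in $U\cX$ or is determined by two earlier terms.
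\end{definition}

\begin{proposition}\label{anchorexists}
Let $\Omega$ and $R_0$ be non-empty finite sets of curves with no common member, and suppose that the members of $R_0$ are thin. Then $R_0$ is anchored by a set $R$ such that every curve of $R\setminus R_0$ intersects every curve of $\Omega$.
\end{proposition}

\begin{proof}
Put $L=\diam\Omega+\diam\cX^+ +2$ and fix $\omega\in\Omega$. Define $R_1,\dots,R_L$ inductively: $R_{i+1}$ consists of two thin curves determining $x$ for each $x\in R_i$, chosen as in the last assertion of Lemma \ref{far}. Every curve of $R_i$ then has distance at least $i+1$ from every curve of $\Omega$.

By Theorem \ref{Wright}, there is an edge path $y_0,\dots,y_s$ which visits all of $R_L$ and stays at distance at least $L$ from $\omega$. Let $o_i\in\cO$ represent the orbit of $y_i$. For $i<s$, choose $u_i\in\Mod(S)$ and $t_i\in\cG$ with $y_i=u_i(o_i)$ and $y_{i+1}=u_it_i(o_{i+1})$. Both $u_it_i$ and $u_{i+1}$ send $o_{i+1}$ to $y_{i+1}$. Hence they are joined by steps through elements which also do so. All these elements form a finite connected set $U$. We have $R_L\subset U\cX$, and each $u\cX^+$ with $u\in U$ contains some $y_i$. So every curve of $U\cX^+$ has distance at least $2$ from every curve of $\Omega$.

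Take $R=R_0\cup\dots\cup R_L\cup U\cX^+$. The required sequence lists $R_L,R_{L-1},\dots,R_0$ in this order.
\end{proof}

\section{Multitwist embeddings}\label{multitwist}

Let $T_x$ denote the Dehn twist about $x$. A \emph{multitwist} with \emph{support} $K$ is a product $\prod_{x\in K}T_x^{e_x}$, where $K$ is a non-empty multicurve and all $e_x$ are non-zero. Two multitwists commute if and only if no curve in the support of one intersects a curve in the support of the other. A \emph{multitwist embedding} is an injective homomorphism $G(\Lambda)\to\Mod(S)$ which sends every vertex to a multitwist. The first part of the next theorem is due to Kim and Koberda \cite[Lemma 2.3]{KK14}.

\begin{theorem}[{\cite[Theorem 3.2 and Proposition 3.9]{KaKu}}]\label{KK}
Let $\Lambda$ be a finite graph.
\begin{enumerate}
\item If $G(\Lambda)\le\Mod(S)$, then there is a multitwist embedding $G(\Lambda)\to\Mod(S)$.
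\item If $\varphi$ is a multitwist embedding and $v_1,\dots,v_m$ is an induced path in $\Lambda$, then there is a chain $x_1,\dots,x_m$ with $x_i\in\supp\varphi(v_i)$.
\end{enumerate}
\end{theorem}

For a set $R$ of curves, we write $G(R)$ for the right-angled Artin group of the subgraph of $\CC(S)$ induced by $R$.

\begin{lemma}\label{rigid}
Suppose that $\xi(S)\ge4$ and that $R$ anchors $R_0$. For every multitwist embedding $\varphi\colon G(R)\to\Mod(S)$ there is $h\in\Mod^\pm(S)$ such that $\supp\varphi(r)=\{h(r)\}$ for all $r\in R_0$.
\end{lemma}

\begin{proof}
Let $U$ be as in Definition \ref{anchor}. Each $x\in U\cX$ lies in a pants decomposition $\Pi\subset R$ which comes with curves $y^*\in R$ as in the definition of $\cX^+$. For $y\in\Pi$, the elements $\varphi(y)$ and $\varphi(y^*)$ do not commute. So some $\gamma_y\in\supp\varphi(y)$ intersects a curve of $\supp\varphi(y^*)$. For $y'\in\Pi\setminus\{y\}$, the element $\varphi(y')$ commutes with $\varphi(y^*)$, so $\gamma_y\notin\supp\varphi(y')$. The union of the supports of the $\varphi(y)$, $y\in\Pi$, is a multicurve containing the $\xi(S)$ distinct curves $\gamma_y$. It therefore contains no other curve, and $\supp\varphi(y)=\{\gamma_y\}$.

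We obtain a map $x\mapsto\gamma_x$ on $U\cX$ which preserves disjointness. It is injective, since two distinct vertices generate a non-cyclic subgroup of $G(R)$. On each rigid set $u\cX$, $u\in U$, it is induced by some $h_u\in\Mod^\pm(S)$. If $u,ut\in U$ with $t\in\cG$, then $h_u$ and $h_{ut}$ agree on $ut\cX_0\subset u\cX\cap ut\cX$, so they are equal. Since $U$ is connected, all $h_u$ equal one element $h$.

Finally, suppose that $r\in R$ is determined by $r',r''\in R$, and that $\varphi(r')$ and $\varphi(r'')$ have supports $\{h(r')\}$ and $\{h(r'')\}$. As $\varphi(r)$ commutes with both, its support is $\{h(r)\}$. The lemma follows by induction along the sequence in Definition \ref{anchor}.
\end{proof}

The following criterion allows us to add vertices without losing injectivity. The semidirect decomposition in its proof is standard.

\begin{lemma}\label{extend}
Let $\Lambda$ and $\Gamma$ be graphs with vertex sets $\cB\sqcup R$ and $\Omega\sqcup R$ which induce the same graph on $R$. For $r\in R$, let $\cB_r\subset\cB$ and $\Omega_r\subset\Omega$ consist of the vertices not adjacent to $r$. Let $\psi\colon\gen{\cB}\to\gen{\Omega}$ be an injective homomorphism with $\psi(\cB_r)\subset\gen{\Omega_r}$ for all $r$. Suppose that
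\begin{equation}\label{double}
\psi^{-1}\bigl(\gen{\Omega_r}\gen{\Omega_{r'}}\bigr)\subset\gen{\cB_r}\gen{\cB_{r'}}
\end{equation}
whenever $r,r'\in R$ are equal or non-adjacent. Then $\psi$ and the identity of $R$ define an embedding $G(\Lambda)\to G(\Gamma)$.
\end{lemma}

\begin{proof}
They clearly define a homomorphism. Let $\tilde\Gamma$ be the graph whose vertices are the pairs $(r,h\gen{\Omega_r})$ with $r\in R$ and $h\in\gen{\Omega}$. Two distinct vertices are declared non-adjacent exactly when their first entries are distinct and non-adjacent and their cosets meet. The group $\gen{\Omega}$ acts on $\tilde\Gamma$ by left multiplication. The assignments
\[
(r,h\gen{\Omega_r})\mapsto hrh^{-1}\qquad\text{and}\qquad r\mapsto(r,\gen{\Omega_r}),
\]
each extended by the identity of $\gen{\Omega}$, respect the defining relations. They are mutually inverse, so $G(\Gamma)\cong G(\tilde\Gamma)\rtimes\gen{\Omega}$. In the same way $G(\Lambda)\cong G(\tilde\Lambda)\rtimes\gen{\cB}$.

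Our homomorphism respects these decompositions. It is $\psi$ on the second factor, and on the first it is induced by the vertex map $(r,w\gen{\cB_r})\mapsto(r,\psi(w)\gen{\Omega_r})$. The cosets $w\gen{\cB_r}$ and $w'\gen{\cB_{r'}}$ meet if and only if $w^{-1}w'\in\gen{\cB_r}\gen{\cB_{r'}}$, and likewise in $\gen{\Omega}$. So \eqref{double} with $r=r'$ shows that the vertex map is injective, and with $r\ne r'$ it shows that the map identifies $\tilde\Lambda$ with an induced subgraph of $\tilde\Gamma$. The homomorphism is thus injective on both factors, and hence injective.
\end{proof}

\section{Double coset tests}\label{tests}

Fix a set $\cD$ of positive integers which is recursively enumerable but not recursive. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is an integer polynomial $\Phi$ such that $n\in\cD$ if and only if $\Phi(n,x_1,\dots,x_q)=0$ has a solution in integers. We translate this condition first into constraints in a free group, and then into a question about double cosets. The alphabets will grow with $n$ but the number of constraints will not. This is what allows the surface to be fixed.

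We write $F(Y)$ for the free group on a set $Y$. For $n\ge1$ let
\[
A_0=\{a,b_0,\dots,b_n\},\qquad \bar A_0=\{\bar x\mid x\in A_0\},\qquad A=A_0\sqcup\bar A_0\sqcup\{d_1,\dots,d_n\},
\]
and put $b=b_0$. We use six \emph{basic retractions} of $F(A)$. The maps $\pi_a$, $\pi_b$ and $\bar\pi$ retract onto $\gen a$, $\gen b$ and $F(\bar A_0)$ respectively, killing all other letters. The maps
\[
\mu\colon\bar x\mapsto x\ \ (x\in A_0),\qquad \theta_-\colon d_i\mapsto b_{i-1},\qquad \theta_+\colon d_i\mapsto b_i
\]
fix all other letters.

\begin{definition}
A \emph{system} consists of variables $v_0,\dots,v_k$, with $k\ge1$, and finitely many constraints of the following two kinds, where $i\ne j$:
\begin{enumerate}
\item[(C1)] $v_i^{-1}v_j\in F(Y)$, where $Y\subset A$;
\item[(C2)] $f(v_i)=f(v_j)$, where $f$ is a basic retraction.
\end{enumerate}
An \emph{$(s,t)$-solution} is a solution in $F(A)$ with $v_0=1$ and $v_1=a^sb^t$.
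\end{definition}

\begin{proposition}\label{system}
One can compute from $n$ a system $\Sigma_n$ with the following properties.
\begin{enumerate}
\item The number of variables and the number of constraints of each kind are independent of $n$.
\item No variable occurs in two constraints of kind {\rm(C2)}.
\item For all non-zero integers $s,t$, the system has an $(s,t)$-solution if and only if $n\in\cD$.
\end{enumerate}
\end{proposition}

The encoding of multiplication by commutation in Step 3 below goes back to B\"uchi and Senger \cite{BS}. For groups it is developed by Ciobanu and Garreta \cite{CG}.

\begin{proof}
Put $\alpha=a^s$ and $\beta=b^t$, and assume $v_0=1$ and $v_1=\alpha\beta$. Call a relation \emph{expressible} if it is equivalent to the solvability of a list of constraints in auxiliary variables, where the list is independent of $s,t$ and depends on $n$ only through the sets $Y$.

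Step 1. The relations $x=y$ and $x\in F(Y)$ are expressible by (C1). A basic retraction $f$ has image of the form $F(Y)$, so $y=f(x)$ is expressed by $y\in F(Y)$ and $f(y)=f(x)$. In particular we may use $\alpha=\pi_a(v_1)$ and $\beta=\pi_b(v_1)$.

Step 2. For $x,y,z\in F(A_0)$, the relation $xy=z$ is expressed by
\[
y'\in F(\bar A_0),\quad \mu(y')=\mu(y),\quad x^{-1}u\in F(\bar A_0),\quad \bar\pi(u)=\bar\pi(y'),\quad \mu(u)=\mu(z).
\]
Indeed, the first two constraints say that $y'$ is the barred copy of $y$. The next two say that $u=xy'$, and then $\mu(u)=xy$. Hence every fixed word equation in $F(A_0)$ is expressible.

Step 3. We represent an integer $i$ by $\alpha^i$. A word $a^eb^t$ with $e\ne0$ is not a proper power, so it generates its own centralizer. Thus $x\in\gen\alpha$ is expressed by
\begin{equation}\label{integer}
u\in F(a,b),\quad [u,\alpha\beta]=1,\quad \pi_a(u)=x.
\end{equation}
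Addition of integers is the group product. For multiplication, let $x=\alpha^i$ and $y=\alpha^j$, so that \eqref{integer} forces $u=(\alpha\beta)^i$. The conditions
\[
u'\in F(a,b),\quad [u',y\beta]=1,\quad \pi_b(u')=\pi_b(u)
\]
have the unique solution $u'=(y\beta)^i$. This is also true when $j=0$, since then $u'\in\gen b$. So $z=\alpha^{ij}$ is expressed by adding $z=\pi_a(u')$.

Step 4. We express $x=\alpha^n$. Consider
\begin{equation}\label{shift}
u\in F(a,d_1,\dots,d_n),\quad \gamma\in\gen{b_n},\quad \beta\alpha\,\theta_+(u)=\theta_-(u)\,\gamma\alpha .
\end{equation}
One solution is $u_0=d_1^t\alpha\,d_2^t\alpha\cdots d_n^t\alpha$ with $\gamma=b_n^t$. We claim that it is the only one. Let $\sigma\colon F(A_0)\to\ZZ$ send $a$ to $0$ and each $b_i$ to $1$. Since $\sigma\theta_+=\sigma\theta_-$ on $F(a,d_1,\dots,d_n)$, every solution has $\gamma=b_n^t$. Then $w=uu_0^{-1}$ satisfies
\[
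\beta\alpha\,\theta_+(w)\,(\beta\alpha)^{-1}=\theta_-(w).
\]
Suppose that some $d_i$ occurs in the cyclic reduction of $w$, and take $i$ maximal. Each of $\theta_\pm$ sends $a,d_1,\dots,d_n$ to distinct letters. So $b_i$ occurs in the cyclic reduction of $\theta_+(w)$ but not in that of its conjugate $\theta_-(w)$, which is impossible. Hence $w=ya^jy^{-1}$ with $y\in F(a,d_1,\dots,d_n)$, and $\theta_-(y)^{-1}\beta\alpha\,\theta_+(y)$ commutes with $a^j$. This element is not in $\gen a$, since $\sigma$ sends it to $t\ne0$. Therefore $j=0$ and $u=u_0$. Now $x=\alpha^n$ is expressed by \eqref{shift} and $x=\pi_a(u)$.

Step 5. Write $\Phi=0$ as an equality of two polynomials with non-negative coefficients. Both are built from $0$, $1$, $n$ and the unknowns by a fixed sequence of additions and multiplications. So Steps 3 and 4 give a system satisfying (1) and (3). To obtain (2), replace each occurrence of a variable in a constraint of kind (C2) by a new variable, required by (C1) to equal the old one.
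\end{proof}

\begin{definition}
A \emph{test} on a finite alphabet $\cB$ consists of a finite graph $\Delta$, subsets $Q_1,Q_2\subset V(\Delta)$, and a homomorphism $F(\cB)\to G(\Delta)$ sending each letter to a (possibly empty) product of distinct commuting vertices. An element of $F(\cB)$ \emph{passes} the test if its image lies in $\gen{Q_1}\gen{Q_2}$. We allow three types of tests, where $X$ and $Y$ are disjoint and possibly empty:
\begin{enumerate}
\item[(I)] $G(\Delta)=F(X\sqcup Y)$, with $Q_1=X$ and $Q_2=Y$;
\item[(II)] $G(\Delta)=F(X\sqcup Y)$, with $Q_1=Q_2=X$;
\item[(III)] $G(\Delta)=F(X)*\bigl(F(Y)\times\gen{q_1}\times\gen{q_2}\bigr)$, with $Q_i=X\cup Y\cup\{q_i\}$.
\end{enumerate}
Given a finite list of tests, let $\Omega$ be the disjoint union of their vertex sets. For $u\in\cB$, let $K_u\subset\Omega$ be the set of vertices occurring in the images of $u$. The \emph{incidence graph} of the list has vertex set $\cB\sqcup\Omega$ and joins each $u\in\cB$ to the members of $K_u$.
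\end{definition}

\begin{lemma}\label{order}
In a test of type {\rm(III)}, suppose that a shortest word for $h\in G(\Delta)$ contains $q_2^{\pm1}$, a letter of $X^{\pm1}$ and $q_1^{\pm1}$ in this order, not necessarily consecutively. Then $h\notin\gen{Q_1}\gen{Q_2}$.
\end{lemma}

\begin{proof}
In a right-angled Artin group, any word can be turned into a shortest one by deleting letters, and two shortest words for the same element differ by swaps of neighbouring commuting letters. By the first fact, an element of $\gen{Q_1}\gen{Q_2}$ has a shortest word in which no $q_2^{\pm1}$ precedes a $q_1^{\pm1}$. By the second, every shortest word for $h$ contains the given pattern, because letters of $X$ commute with neither $q_1$ nor $q_2$.
\end{proof}

The constraints of $\Sigma_n$ may have unwanted solutions with $s=t=0$. In the next proposition the variables are recorded only as conjugators of new letters, whose exponents are tied to $s$ and $t$. The unwanted solutions then all give the trivial element.

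\begin{proposition}\label{testprop}
One can compute from $n$ an alphabet $\cB$, with $|\cB|\ge2$, and a finite list of tests on $\cB$ with the following properties.
\begin{enumerate}
\item The number of tests of each type is independent of $n$.
\item The homomorphism of one test is the identity of $F(\cB)$.
\item The incidence graph is a forest, and $|K_u|\ge2$ for all $u\in\cB$.
\item Some non-trivial element of $F(\cB)$ passes all the tests if and only if $n\in\cD$. No single letter passes all the tests.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cB=A\sqcup\{m_0,\dots,m_k\}$, with one \emph{marker} $m_i$ for each variable $v_i$ of $\Sigma_n$. Let $\rho\colon F(\cB)\to F(A)$ kill the markers. Each constraint $f(v_i)=f(v_j)$ of kind (C2) gives a \emph{matched pair} $\{m_i,m_j\}$. These pairs are disjoint, so they are among the edges of some tree $\Upsilon$ with vertex set $\{a,b,m_0,\dots,m_k\}$.

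The tests are as follows. Unless otherwise stated, a letter of $\cB$ is sent to itself if it belongs to $X\cup Y$, and is killed if it does not.
\begin{enumerate}
\item[(T0)] Type (II) with $(X,Y)=(\cB,\emptyset)$.
\item[(T1)] For each $i$, type (III) with $(X,Y)=(\cB\setminus\{m_i\},\emptyset)$ and $m_i\mapsto q_1q_2$.
\item[(T2)] Type (II) with $(X,Y)=(\{a,b\},A\setminus\{a,b\})$, and type (I) with $(X,Y)=(\{a\},A\setminus\{a\})$.
\item[(T3)] Type (I) with $(X,Y)=(\{m_0\},A)$, and type (I) with $(X,Y)=(A,\{m_1\})$.
\item[(T4)] For each constraint $v_i^{-1}v_j\in F(Y)$, two tests of type (III) with this $Y$ and with $X=A\setminus Y$. One sends $(m_i,m_j)$ to $(q_1,q_2)$, and the other sends it to $(q_2,q_1)$.
\item[(T5)] For each basic retraction $f$, a single test of type (II). Here $X=A$, and $Y$ has one new letter for each constraint $f(v_i)=f(v_j)$ involving $f$. Both $m_i$ and $m_j$ are sent to that letter, and each $x\in A$ is sent to $f(x)$.
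\item[(T6)] For each edge of $\Upsilon$ which is not a matched pair, type (II) with $X=\emptyset$ and $Y$ consisting of one new letter. Both ends of the edge are sent to that letter.
\end{enumerate}

Properties (1) and (2) are clear, and (T0) and (T1) give $|K_u|\ge2$. In the incidence graph, each vertex of $\Omega$ has degree at most two. Those of degree two come from (T5) and (T6). They connect the following pairs of letters, each exactly once:
\[
\{x,\bar x\}\ (x\in A_0),\qquad \{d_i,b_{i-1}\},\qquad \{d_i,b_i\},\qquad\text{the edges of }\Upsilon.
\]
The first three families form two disjoint trees, which meet $\Upsilon$ only in $a$ and only in $b$ respectively. This proves (3).

We turn to (4). An \emph{$m_i$-syllable} of $w\in F(\cB)$ is a maximal non-empty subword of the form $m_i^e$ in the reduced word for $w$. If $w$ has at most one, then it passes the $i$th test (T1), since $q_1^eq_2^e$ can be split between the two factors. If $w$ has two, then it fails that test by Lemma \ref{order}. Also, $w$ passes (T2) if and only if $\rho(w)\in\gen a\gen b$.

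Call $w$ \emph{marked} if it has exactly one $m_i$-syllable $m_i^{e_i}$ for each $i$. In that case let $v_i\in F(A)$ be the image under $\rho$ of the part of $w$ preceding this syllable.

\begin{claim}\label{marked}
A marked element $w$ passes {\rm(T3)} if and only if $v_0=1$ and $v_1=\rho(w)$. It passes {\rm(T4)} if and only if the $v_i$ satisfy all constraints of kind {\rm(C1)}. If it passes {\rm(T5)}, then they satisfy all constraints of kind {\rm(C2)}.
\end{claim}

\begin{proof}
The images of $w$ in (T3) are $v_im_i^{e_i}v_i^{-1}\rho(w)$ for $i=0,1$. This gives the first assertion.

For the second, note that a constraint $v_i^{-1}v_j\in F(Y)$ is symmetric in $i$ and $j$. So we may assume that $m_i$ precedes $m_j$ in $w$. The test sending $(m_i,m_j)$ to $(q_1,q_2)$ is then passed automatically. In the other test the image of $w$ is
\[
v_i\cdot q_2^{e_i}(v_i^{-1}v_j)q_1^{e_j}\cdot v_j^{-1}\rho(w).
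\]
The outer factors lie in $\gen{Q_1}\cap\gen{Q_2}$ and may be ignored. If $v_i^{-1}v_j\in F(Y)$, the middle factor equals $q_1^{e_j}(v_i^{-1}v_j)q_2^{e_i}$, and the test is passed. Otherwise the reduced word for $v_i^{-1}v_j$ contains a letter of $X^{\pm1}$, and the test is failed by Lemma \ref{order}.

For the third, let $y$ be the letter of a constraint $f(v_i)=f(v_j)$, where again $m_i$ precedes $m_j$. Killing the other letters of $Y$ in (T5) shows that $y^{e_i}f(v_i^{-1}v_j)y^{e_j}\in F(A)$. This forces $f(v_i^{-1}v_j)=1$.
\end{proof}

Suppose that $w\ne1$ passes all the tests. By (T5) and (T6), the two ends of each edge of $\Upsilon$ have opposite exponent sums in $w$. So the exponent sums of $a,b,m_0,\dots,m_k$ all have the same absolute value. If it were zero, then $w$ would contain no marker by (T1), and (T2) would give $w=\rho(w)=1$. Hence it is non-zero. It follows that $w$ is marked, so it is not a single letter, and that $\rho(w)=a^sb^t$ with $s,t\ne0$. By Claim \ref{marked}, the $v_i$ form an $(s,t)$-solution of $\Sigma_n$. Thus $n\in\cD$.

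Conversely, let $n\in\cD$. Choose $\epsilon\colon V(\Upsilon)\to\{\pm1\}$ taking opposite values on adjacent vertices. Take an $(\epsilon(a),\epsilon(b))$-solution $(v_i)$ of $\Sigma_n$ and put
\[
w=\Bigl(\prod_i v_i\,m_i^{\epsilon(m_i)}\,v_i^{-1}\Bigr)a^{\epsilon(a)}b^{\epsilon(b)},
\]
where the factors are ordered so that the two factors of each matched pair are consecutive. This element is marked, hence non-trivial, and its associated elements of $F(A)$ are the given $v_i$. It passes (T0), (T1), (T2) and (T6) by construction, and (T3) and (T4) by Claim \ref{marked}. In the test (T5) for $f$, the two factors belonging to a constraint $f(v_i)=f(v_j)$ have mutually inverse images, and all other factors in the parentheses are killed. So $w$ passes (T5) too.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{forest}}\label{proofs}

We deduce Theorem \ref{main} from the following more precise statement.

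\begin{theorem}\label{precise}
There is a constant $\xi_0$ with the following property. For each $S$ with $\xi(S)\ge\xi_0$, there are computable sequences of finite graphs $\Lambda_n$ and $\Gamma_n$ such that $\Lambda_n$ is connected with at least two vertices, $\Gamma_n\le\CC(S)$, and the following are equivalent:
\[
\text{\rm(a) } n\notin\cD;\qquad \text{\rm(b) } G(\Lambda_n)\le G(\Gamma_n);\qquad \text{\rm(c) } G(\Lambda_n)\le\Mod(S).
\]
\end{theorem}

\begin{proof}
Take the tests of Proposition \ref{testprop}. Let $\Xi_n$ be the disjoint union of their graphs together with two new non-adjacent vertices $z_1,z_2$, where $z_i$ is joined to the vertices outside $Q_i$ in every test. Its vertex set is $\Omega\sqcup\{z_1,z_2\}$. The subgroup $\gen\Omega$ of $G(\Xi_n)$ is the direct product of the groups of the tests. The tests together define a homomorphism
\[
\psi\colon F(\cB)\to\gen\Omega,\qquad \psi(u)=\prod_{x\in K_u}x\quad(u\in\cB),
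\]
which is injective by Proposition \ref{testprop} (2). If $\Omega_{z_i}$ denotes the set of vertices of $\Omega$ not adjacent to $z_i$, then
\begin{equation}\label{pass}
w\text{ passes all the tests}\iff\psi(w)\in\gen{\Omega_{z_1}}\gen{\Omega_{z_2}}.
\end{equation}

The graph $\Xi_n$ is a blow-up of the graph $\Theta$ in which the sets $X$ and $Y$ of each test are replaced by single vertices. According to its type, a test contributes to $\Theta$
\begin{enumerate}
\item[(I)] a path $z_1,Y,X,z_2$;
\item[(II)] a path $z_1,Y,z_2$, with a leaf $X$ attached to $Y$;
\item[(III)] a path $z_1,q_2,X,q_1,z_2$, with a leaf $Y$ attached to $X$.
\end{enumerate}
These pieces share only $z_1$ and $z_2$, so $\Theta$ is planar. It is independent of $n$ by Proposition \ref{testprop} (1). Let $\xi_0$ be the number $4N$ of Lemma \ref{planar}, and fix $S$ with $\xi(S)\ge\xi_0$.

A \emph{frame} for $n$ consists of the following data.
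\begin{enumerate}
\item[(F1)] An identification of $\Xi_n$ with an induced subgraph of $\CC(S)$. For any curve $r\notin\Omega$, we then write $\Omega_r$ for the set of curves of $\Omega$ that do not intersect $r$.
\item[(F2)] Curves $r_u$, $r'_u$ and $r_{u,x}$ outside $\Omega$, for $u\in\cB$ and $x\in K_u$, which all intersect one another and intersect $z_1$ and $z_2$. We require that $r_u$ and $r'_u$ determine $K_u$, and that
\[
\Omega_{r_u}=\Omega_{r'_u}=K_u,\qquad \Omega_{r_{u,x}}=K_u\setminus\{x\}.
\]
Let $R_0$ consist of these curves together with $z_1$ and $z_2$.
\item[(F3)] A set $R$ anchoring $R_0$, such that every curve of $R\setminus R_0$ intersects every curve of $\Omega$.
\end{enumerate}

\begin{claim}
A frame exists, and one can be computed from $n$.
\end{claim}

\begin{proof}
Lemma \ref{planar} gives (F1) in such a way that $z_1$, $z_2$ and all the multicurves $K_u$ and $K_u\setminus\{x\}$ are thin. Apply Lemma \ref{far} to these multicurves $K$ in turn. At each step take as its finite set the curves of $\Xi_n$ outside $K$ and all curves chosen at earlier steps, and for $K=K_u\setminus\{x\}$ keep only one of the two new curves. This gives (F2) with all members of $R_0$ thin. Proposition \ref{anchorexists} then gives (F3).

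Represent curves by normal coordinates, and mapping classes by words in a finite generating set. One can compute images of curves under mapping classes, put curves in minimal position by removing bigons, and identify the complementary regions. Hence one can decide whether two curves are equal, whether they intersect, and whether they determine a given multicurve. The finite sets $\cG$, $\cX$ and $\cX^+$ do not depend on $n$. So we may enumerate all candidates for a frame, each together with a set $U$ and a sequence as in Definition \ref{anchor}, and check them one by one. The search stops because a frame exists.
\end{proof}

Let $\Gamma_n$ be the subgraph of $\CC(S)$ induced by $\Omega\sqcup R$. Let $\Lambda_n$ be the graph on $\cB\sqcup R$ in which
\begin{itemize}
\item any two letters of $\cB$ are adjacent,
\item two curves of $R$ are adjacent if they intersect, and
\item $u\in\cB$ and $r\in R$ are adjacent unless $K_u\subset\Omega_r$.
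\end{itemize}
Define $\cB_r$ as in Lemma \ref{extend}. The set $K_u$ contains exactly one vertex of the identity test, namely the copy of $u$. So $K_{u'}\subset K_u$ only if $u'=u$. Moreover $K_u\not\subset\Omega_{z_i}$ by \eqref{pass}, since no letter passes all the tests. Therefore $\cB_r=\{u\}$ for $r\in\{r_u,r'_u\}$, and $\cB_r=\emptyset$ for all other $r\in R$. In particular $\Lambda_n$ is connected, and $\cB\cup\{z_1,z_2\}$ generates the subgroup $F(\cB)*\ZZ^2$ of $G(\Lambda_n)$.

(a)$\Rightarrow$(b). We apply Lemma \ref{extend} to $\psi$. By definition $\psi(\cB_r)\subset\gen{\Omega_r}$, so only \eqref{double} has to be checked. Since $n\notin\cD$, Proposition \ref{testprop} (4) and \eqref{pass} give
\[
\psi^{-1}\bigl(\gen{\Omega_{z_1}}\gen{\Omega_{z_2}}\bigr)=\{1\}.
\]
This proves \eqref{double} for $(z_1,z_2)$ and, by taking inverses, for $(z_2,z_1)$. By (F2), any other pair of distinct non-adjacent vertices of $R$ contains a curve $r'\notin R_0$, and such a curve has $\Omega_{r'}=\emptyset$. So it remains to show that $\psi^{-1}\gen{\Omega_r}\subset\gen{\cB_r}$ for each $r\in R$.

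For $r\notin R_0$ this is the injectivity of $\psi$, and for $r=z_i$ it follows from the last display. In the other cases $\Omega_r\subset K_u$ for the corresponding letter $u$. If $\psi(w)\in\gen{\Omega_r}$, then projecting to the identity test gives $w=u^j$ for some $j$. This suffices for $r_u$ and $r'_u$. For $r=r_{u,x}$, the exponent of $x$ in $\psi(u^j)$ must vanish, so $j=0$.

(b)$\Rightarrow$(c). This follows from Koberda's theorem, since $\Gamma_n\le\CC(S)$.

(c)$\Rightarrow$(a). By Theorem \ref{KK} (1), there is a multitwist embedding $\varphi$ of $G(\Lambda_n)$. Apply Lemma \ref{rigid} to its restriction to $G(R)$. After conjugating $\varphi$ by an element of $\Mod^\pm(S)$, we may assume that $\varphi(r)$ is a non-zero power of $T_r$ for every $r\in R_0$.

Let $u\in\cB$. It commutes with $r_u$ and $r'_u$, which determine $K_u$. Hence $\supp\varphi(u)\subset K_u$. For $x\in K_u$, the letter $u$ does not commute with $r_{u,x}$, and $x$ is the only curve of $K_u$ which intersects $r_{u,x}$. As $\varphi$ is injective, $x\in\supp\varphi(u)$. Thus
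\[
\varphi(u)=\prod_{x\in K_u}T_x^{e(u,x)}\qquad\text{with all }e(u,x)\ne0.
\]
Since the incidence graph is a forest, there are non-zero integers $k_u$ $(u\in\cB)$ and $l_x$ $(x\in\Omega)$ such that $k_u\,e(u,x)=l_x$ whenever $x\in K_u$. Indeed, we can solve these equations in non-zero rationals, working outwards from a root in each tree, and then clear denominators. Let $\kappa$ be the injective endomorphism $u\mapsto u^{k_u}$ of $F(\cB)$. Let $\lambda\colon G(\Xi_n)\to\Mod(S)$ be the homomorphism given by $x\mapsto T_x^{l_x}$ and $z_i\mapsto\varphi(z_i)$. Then $\varphi\kappa=\lambda\psi$ on $F(\cB)$.

Suppose that $n\in\cD$. By Proposition \ref{testprop} (4) and \eqref{pass}, there is $w\ne1$ with $\psi(w)=h_1h_2$, where $h_i\in\gen{\Omega_{z_i}}$ commutes with $z_i$. Put $w'=\kappa(w)\ne1$. Then
\[
\varphi\bigl([z_1,w'z_2w'^{-1}]\bigr)=\lambda\bigl([z_1,h_1z_2h_1^{-1}]\bigr)=\lambda\bigl(h_1[z_1,z_2]h_1^{-1}\bigr)=1.
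\]
But $[z_1,w'z_2w'^{-1}]$ is non-trivial in the free product $F(\cB)*\ZZ^2$. This contradicts the injectivity of $\varphi$. Hence $n\notin\cD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the graphs $\Lambda$ with $G(\Lambda)\le\Mod(S)$ can be enumerated. By Theorem \ref{precise}, the complement of $\cD$ is then recursively enumerable. Since $\cD$ is also recursively enumerable, it is recursive, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forest}]
By Theorem \ref{forestcurves} and Koberda's theorem, it is enough to show that $G(\Lambda)\le\Mod(S)$ implies $\Lambda\le\CC(S)$. This reduction is due to Katayama \cite{Ka1,Ka2}, and we recall how it follows from Theorem \ref{KK}.

Take a multitwist embedding, and lift each path $P_{m_i}$ to a chain in the supports of its vertices. The $j$ isolated vertices generate $\ZZ^j$, so their supports form a multicurve with at least $j$ members. Choose $j$ of them. Curves chosen for different components of $\Lambda$ do not intersect, because the corresponding multitwists commute. They are also distinct, because each curve of a chain intersects another curve of the same chain. Together the chosen curves span a copy of $\Lambda$.
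\end{proof}

\section{Embeddability into braid groups and between RAAGs}\label{applications}

\begin{proof}[Proof of Corollary \ref{braid}]
The surface $S=S_{0,p+1}$ has complexity $p-2\ge\xi_0$. Let $\Lambda_n$ be the graphs of Theorem \ref{precise} for $S$. They are connected and have at least two vertices, so $G(\Lambda_n)$ has trivial center. By \cite[Lemma 4.2]{KaKu}, a right-angled Artin group with trivial center embeds in $B_p$ if and only if it embeds in $\Mod(S_{0,p+1})$. By \cite[Lemma 3.1]{KaKu}, a right-angled Artin group contained in a group embeds in each of its subgroups of finite index. Hence each of $G(\Lambda_n)\le B_p$ and $G(\Lambda_n)\le PB_p$ is equivalent to $n\notin\cD$. An algorithm for either question would decide membership in $\cD$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{raag}]
Apply Theorem \ref{precise} to $S=S_{0,\xi_0+3}$. An algorithm deciding whether $G(\Lambda_n)\le G(\Gamma_n)$ would decide membership in $\cD$. Moreover $G(\Gamma_n)\le\Mod(S)$, and abelian subgroups of $\Mod(S)$ have rank at most $\xi(S)=\xi_0$ by \cite[Theorem A]{BLM}. So $G(\Gamma_n)$ does not contain $\ZZ^{\xi_0+1}$.
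\end{proof}

\end{document}
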